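\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\vol}{vol}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\tB}{\widetilde B}
\newcommand{\tV}{\widetilde V}
\newcommand{\ti}{\tilde\iota}
\newcommand{\I}{\mathcal I}

\title{Scalar curvature integrals, gap theorems and the topology of nonpositively curved manifolds}
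\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove a covering inequality for volumes on complete $n$-manifolds of nonpositive sectional curvature, whose only error term is an integral of the scalar curvature $R$. It yields an optimal gap theorem: if the average of $|R|$ over the ball $B_r(o)$ is $o(r^{-2})$, then the manifold is flat. Nothing is assumed about the fundamental group or the volume growth, and the curvature need not be bounded below. As a second application, we show that the Betti numbers and the rank of the fundamental group of a closed negatively curved manifold are at most $C(n)\int|R|^{n/2}$. For $n\ge4$ the same bound holds for the logarithm of the order of the torsion in homology. This gives a scale invariant strengthening, for closed manifolds, of theorems of Gromov and of Bader, Gelander and Sauer.
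\end{abstract}

\section{Introduction}

In 1981, Mok, Siu and Yau \cite{MSY} discovered that certain complete K\"ahler manifolds must be flat if their curvature has one sign and decays faster than quadratically. Greene and Wu \cite{GW2} then obtained Riemannian gap theorems of this type for manifolds with a pole (see also \cite{BGS}). These results assume pointwise decay. Dong and Lin \cite{DL} derived a gap theorem from a monotonicity formula for the stress-energy tensor of the Ricci form. Besides an integral growth condition, it requires a K\"ahler metric of constant scalar curvature, a pole, and a pointwise quadratic bound on the radial curvature.

The natural quantity in this problem is the scale invariant average
\begin{equation}\label{k}
k(r)=\frac{r^2}{\vol B_r(o)}\int_{B_r(o)}|R|\,dv,
\end{equation}
where $R$ is the scalar curvature. Ni \cite{Ni} proved that a complete K\"ahler manifold of nonnegative bisectional curvature with $k(r)\to0$ is flat. Riemannian versions for nonnegative curvature were obtained in \cite{CL1,CLL}, and recently Chan and Lee \cite{CL2} proved the exact analogue for nonnegative complex sectional curvature. In all these settings the Bishop--Gromov theorem is available. Under nonpositive curvature it is not. The volume may grow at any rate, and the fundamental group may be non-amenable, so that an average over a ball need not be comparable to the corresponding average in the universal cover.

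In this paper we prove the optimal gap theorem for nonpositive curvature: \emph{every complete Riemannian manifold of nonpositive sectional curvature with $k(r)\to0$ is flat} (see Theorem 4.3). Its topology is arbitrary. The condition cannot be weakened to $\limsup k(r)\le\varepsilon$ for any $\varepsilon>0$. Along the way we obtain a substitute for the Bishop--Gromov theorem which involves only the averages of $|R|$ over concentric balls (see Theorem 4.1).

The same method applies to closed manifolds. Gromov \cite{Gr,BGS} proved that the Betti numbers of a closed manifold with sectional curvature in $[-1,0)$ are at most $C(n)\vol(M)$. Bader, Gelander and Sauer \cite{BGSa} proved the corresponding bound for torsion when $n\ne3$. We remove the lower curvature bound. \emph{For every closed negatively curved $n$-manifold and every field $\mathbb F$,}
\[
\rank\pi_1(M)+\sum_j b_j(M;\mathbb F)\le C(n)\int_M|R|^{n/2}dv,
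\]
\emph{and $\log|\tors H_j(M;\mathbb Z)|$ obeys the same bound if $n\ge4$} (see Theorem 5.2). For surfaces the inequality follows from the Gauss--Bonnet theorem. An integral scalar curvature bound for the simplicial volume was recently obtained in \cite{OA}. We do not use it, and we know of no way to deduce bounds on Betti numbers from it.

Both results come from one inequality (see Theorem 3.1). To prove it, we choose a Poisson point process in the universal cover and form a semiconvex envelope with obstacles at these points. The Monge--Amp\`ere measure of the envelope sits on the contact set, as in the Alexandrov--Bakelman--Pucci method (cf. \cite{Ca}). We compare this measure with the volume by flowing along geodesics. The error is a curvature term multiplied by $n-1$ eigenvalues of a Hessian, for which there is no upper bound. A chain of divergence identities removes these eigenvalues one at a time, until only the scalar curvature is left.

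Several ingredients have precedents. The terms quadratic in the curvature have a good sign by Milnor's lemma on the four-dimensional Gauss--Bonnet integrand \cite{Ch}. Xu \cite{Xu} used this lemma in a related way on the distance spheres of nonnegatively curved manifolds. Taking expectations in order to integrate by parts on a non-amenable cover is a form of the mass transport principle \cite{BS}, and random nets were used to study Betti numbers in \cite{ABBG}. Estimates in the direction opposite to ours, bounding $\int|R|$ from above, are due to Petrunin \cite{Pe} and Fujioka \cite{Fu}.

\section{Conservation laws and semiconvex functions}

Throughout, $(M,g)$ is a complete connected Riemannian manifold of dimension $n\ge2$ with nonpositive sectional curvature. Let $\pi:X\to M$ be the universal cover and $\Gamma$ its deck group. We write $|E|$ for the volume of a set $E$, and $E_s$ for its closed $s$-neighbourhood. Open balls in $X$ are denoted by $\tB(x,r)$. For $x\in M$ we write $\tilde x$ for a lift and put $\tV(x,r)=|\tB(\tilde x,r)|$. The letters $C,c$ denote positive constants depending only on $n$, unless something else is said.

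By the comparison theorems, $d^2$ is smooth on $X\times X$ and $\Hess\frac12d(x,\cdot)^2\ge g$. Moreover $\tV(x,r)/(\omega_nr^n)$ is nondecreasing in $r$ and at least $1$, where $\omega_n$ is the volume of the Euclidean unit ball.

We begin by applying the stress-energy method of \cite{DL} to the Einstein tensor. The same contraction is used for nonnegative curvature in \cite{Xu}.

\begin{lemma}\label{mono}
For $x\in X$, the function $r^{2-n}\int_{\tB(x,r)}|R|$ is nondecreasing in $r$.
\end{lemma}

\begin{proof}
The tensor $G=\Ric-\frac R2g$ is divergence free. In any orthonormal basis, $G(e_1,e_1)=-\sum_{1<i<j}\sec(e_i,e_j)$. Hence $0\le G\le\frac12|R|g$, and $\operatorname{tr}G=\frac{n-2}2|R|$. The divergence theorem gives
\[
\frac r2\int_{\partial\tB(x,r)}|R|\ge r\int_{\partial\tB(x,r)}G(\nu,\nu)
=\int_{\tB(x,r)}\Big\langle G,\Hess\frac{d(x,\cdot)^2}2\Big\rangle
\ge\frac{n-2}2\int_{\tB(x,r)}|R|.\qedhere
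\]
\end{proof}

We need higher order versions of the law $\dv G=0$, which are easiest to derive with double forms. A double form of type $(p,q)$ is a section of $\Lambda^pT^*X\otimes\Lambda^qT^*X$. The product is $(\alpha\otimes\beta)(\alpha'\otimes\beta')=(\alpha\wedge\alpha')\otimes(\beta\wedge\beta')$. Thus forms of types $(p,q)$ and $(p',q')$ commute up to the sign $(-1)^{pp'+qq'}$. We identify symmetric endomorphisms with symmetric forms of type $(1,1)$, and forms of type $(n,n)$ with functions. The operator $D=\sum_i(e^i\otimes1)\nabla_{e_i}$ is an antiderivation with respect to the first degree. Define the $(2,2)$-form
\[
\cR(Y_1,Y_2;Y_3,Y_4)=\big\langle\big([\nabla_{Y_1},\nabla_{Y_2}]-\nabla_{[Y_1,Y_2]}\big)Y_3,Y_4\big\rangle .
\]
Then $Dg=0$ and $D\cR=0$. For orthonormal vectors, $\cR(e_i,e_j;e_i,e_j)=-\sec(e_i,e_j)\ge0$.

\begin{lemma}[Milnor, see \cite{Ch}]\label{milnor}
$\cR^2(Y_1,\dots,Y_4;Y_1,\dots,Y_4)\ge0$ for all tangent vectors $Y_1,\dots,Y_4$.
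\end{lemma}

\begin{proof}
It suffices to check this on one orthonormal basis of each four-dimensional subspace. Let $\Pi$ be a plane of extremal curvature in the subspace. Choose bases $e_1,e_2$ of $\Pi$ and $e_3,e_4$ of $\Pi^\perp$ so that $\sec(e_1,e_3)$ is extremal among such choices. The first variation gives
\[
\cR_{1213}=\cR_{1214}=\cR_{1223}=\cR_{1224}=\cR_{1323}=\cR_{1314}=0.
\]
In this basis the quantity in question is twice
\[
\cR_{1212}\cR_{3434}+\cR_{1313}\cR_{2424}+\cR_{1414}\cR_{2323}+\cR_{1234}^2+\cR_{1324}^2+\cR_{1423}^2\ge0.\qedhere
\]
\end{proof}

Let $v(\cdot,t)$, $0\le t\le1$, be a smooth family of gradient fields on an open subset of $X$ such that
\begin{equation}\label{flow}
\partial_tv+\nabla_vv=0.
\end{equation}
Set
\[
\tau=1-t,\qquad H=\nabla v,\qquad A=g+\tau H,\qquad \cK=\cR(v,\cdot\,;v,\cdot)\ge0 .
\]
Let $e_1,\dots,e_n$ be an orthonormal eigenbasis of $A$, with eigenvalues $a_1,\dots,a_n$. Denote by $\sigma_k(a|I)$ the $k$-th elementary symmetric function of the $a_i$ with $i\notin I$. For $0\le k\le n-1$ define
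\begin{gather*}
q_k=\sum_{i<j}\sigma_k(a|ij)\,\cR_{ijij},\qquad m_k=\sum_j\sigma_k(a|j)\,\cK_{jj},\\
F_k=\sum_{i\ne j}\sigma_k(a|ij)\,\cR(v,e_j;e_i,e_j)\,e_i .
\end{gather*}
In particular $q_0=\frac12|R|$, $m_0=-\Ric(v,v)$, $q_{n-1}=0$ and $F_{n-1}=0$.

\begin{lemma}\label{laws}
The quantities $q_k,m_k,F_k$ are smooth, and
\begin{gather}
(\partial_t+\nabla_v)A+HA=\tau\cK,\label{ricc}\\
\partial_t\det A+\dv(v\det A)=\tau m_{n-1}.\label{det}
\end{gather}
Wherever $A\ge0$, all $q_k$ and $m_k$ are nonnegative, and for $0\le k\le n-2$
\begin{gather}
\tau\big(\partial_tq_k+\dv(q_kv-F_k)\big)\ge(k+1)q_{k+1}-(n-2-k)q_k,\label{q}\\
\langle F_k,Av\rangle=m_{k+1}-\langle F_{k+1},v\rangle,\qquad |F_k|\le\tfrac12m_k+(n-1)q_k.\label{F}
\end{gather}
\end{lemma}

\begin{proof}
Let $\iota$ and $\ti$ be the contractions with $v$ in the first and the second factor. Then $\cK=\iota\ti\cR$, and the Ricci identity reads $DH=\ti\cR$. Since
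\[
\frac{A^kg^l}{k!\,l!}=\sum_{|I|=k+l}\sigma_k(a|I^c)\,e^I\otimes e^I,
\]
we have, with $l=n-2-k$,
\[
q_k=\frac{\cR A^kg^l}{k!\,l!},\qquad
\langle F_k,\xi\rangle=\frac{(\xi^\flat\otimes1)(\iota\cR)A^kg^l}{k!\,l!},\qquad
m_k=\frac{\cK A^kg^{l+1}}{k!\,(l+1)!}.
\]
This shows smoothness, and also that $\dv F_k=D\big((\iota\cR)A^kg^l\big)/(k!\,l!)$.

Consider the derivation $L=\partial_t+D\iota+\iota D$. On an $(n,n)$-form $f$ it is given by $Lf=\partial_tf+\dv(fv)$. We have $Lg=D(1\otimes v^\flat)=H$ and $L\cR=D\iota\cR$. By \eqref{flow},
\[
LH=D\big(1\otimes(\partial_tv+\nabla_vv)^\flat\big)+\iota DH=\cK .
\]
Hence $LA=\tau\cK$, which is \eqref{ricc}. Applying $L$ to $A^n/n!$ gives \eqref{det}.

Next, using $DA=\tau\ti\cR$, we compute
\begin{align*}
L(\cR A^kg^l)&=(D\iota\cR)A^kg^l+k\tau\,\cR\cK A^{k-1}g^l+l\,\cR A^kHg^{l-1},\\
D\big((\iota\cR)A^kg^l\big)&=(D\iota\cR)A^kg^l-k\tau\,(\iota\cR)(\ti\cR)A^{k-1}g^l .
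\end{align*}
Subtract, and use $\cR\cK+(\iota\cR)(\ti\cR)=\frac12\iota\ti(\cR^2)$ and $\tau H=A-g$. We find that the left side of \eqref{q} minus the right side equals
\[
\frac{\tau^2}2\sum_{|I|=3}\sigma_{k-1}(a|I)\,\cR^2(v,e_I;v,e_I),
\]
where $\sigma_{-1}=0$. This is nonnegative by Lemma \ref{milnor}.

The identity in \eqref{F} follows from $a_i\sigma_k(a|ij)=\sigma_{k+1}(a|j)-\sigma_{k+1}(a|ij)$. Finally, each form $\cR(\cdot,e_j;\cdot,e_j)$ is positive semidefinite, so $\cR(v,e_j;e_i,e_j)^2\le\cK_{jj}\cR_{ijij}$. Since $\sigma_k(a|ij)\le\sigma_k(a|j)$, the Cauchy--Schwarz inequality gives $|F_k|^2\le2(n-1)m_kq_k$. This implies the inequality in \eqref{F}.
\end{proof}

We now introduce the functions whose gradients will start the flow \eqref{flow}.

\begin{definition}
A function $w$ on $X$ is called \emph{semiconvex} if $w(\gamma(t))+t^2/2$ is convex for every unit speed geodesic $\gamma$. For a locally finite set $P\subset X$, the \emph{envelope} of $P$ is
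\[
u_P=\sup\{w:\ w\text{ is semiconvex},\ w\le0\text{ on }X,\ w\le-\tfrac12\text{ on }P\}.
\]
\end{definition}

The function $u=u_P$ is semiconvex, $-\frac12\le u\le0$, and $u=-\frac12$ on $P$. If $u\circ\gamma$ has right derivative $b\ge0$ at $0$, then $0\ge u(\gamma(b))\ge-\frac12+\frac{b^2}2$. So $u$ is $1$-Lipschitz.

For $y\in X$, the function $u+d(\cdot,y)^2$ has second derivative at least $1$ along unit speed geodesics. It therefore has a unique minimum point $Jy$, and
\begin{equation}\label{strong}
u(x)+d(x,y)^2\ge u(Jy)+d(Jy,y)^2+\tfrac12d(x,Jy)^2\qquad(x\in X).
\end{equation}
Adding two such inequalities, we get for $x=Jy$ and $x'=Jy'$
\[
d(x,x')^2\le d(x',y)^2+d(x,y')^2-d(x,y)^2-d(x',y')^2 .
\]
On a bounded set the right side is at most a constant times $d(x,x')\,d(y,y')$, because $d^2$ is smooth. Also $d(Jy,y)\le\frac12$, because $u$ is $1$-Lipschitz. Hence $J$ and
\[
\Phi:X\to TX,\qquad\Phi(y)=2\exp_{Jy}^{-1}(y),
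\]
are locally Lipschitz, with bounds independent of $P$. The minimality of $Jy$ and semiconvexity give
\begin{equation}\label{support}
u(\exp_{Jy}\eta)\ge u(Jy)+\langle\Phi(y),\eta\rangle-\tfrac12|\eta|^2\qquad(\eta\in T_{Jy}X).
\end{equation}
Taking $\eta=\Phi(y)$ shows that $|\Phi(y)|^2\le-2u(Jy)$.

Orient $X$, and define an $n$-form on $TX$ by $\Theta(Z_1,\dots,Z_n)=dv(Z_1^h+Z_1^v,\dots,Z_n^h+Z_n^v)$, where $Z^h,Z^v$ are the horizontal and vertical parts of $Z$. For a smooth function $w$ we have $(\nabla w)^*\Theta=\det(g+\Hess w)\,dv$.

\begin{lemma}\label{degenerate}
Suppose that $J$ is differentiable at $y_0$, and that $x_0=Jy_0$ satisfies $x_0\notin P$ and $u(x_0)<0$. Then $\Phi^*\Theta=0$ at $y_0$.
\end{lemma}

\begin{proof}
Let $a,b:T_{y_0}X\to T_{x_0}X$ be the horizontal and vertical parts of $d\Phi$. Suppose to the contrary that $a+b$ is invertible.

Since $J$ is continuous, $U(y)=\min_x\,(u(x)+d(x,y)^2)$ is of class $C^1$, with $dU(y)=(\partial_yd^2)(Jy,y)$. So $dU$ is differentiable at $y_0$. The function
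\[
\Psi(\eta,z)=U(\exp_{y_0}z)-d(\exp_{x_0}\eta,\exp_{y_0}z)^2
\]
thus has a symmetric second derivative $\mathcal B$ at the origin. Put $Q(\zeta)=\frac12\mathcal B(\zeta,\zeta)$ and $\xi=\Phi(y_0)$. Then
\begin{equation}\label{taylor}
u(\exp_{x_0}\eta)\ge\Psi(\eta,z)=u(x_0)+\langle\xi,\eta\rangle+Q(\eta,z)+o(|\eta|^2+|z|^2).
\end{equation}
Along the graph of $J$ we have $\partial_z\Psi=0$, and $\partial_\eta\Psi$ is the covector $\Phi^\flat$ written in normal coordinates. Differentiating these relations gives
\begin{equation}\label{B}
\mathcal B\big((az,z),(\eta',z')\big)=\langle bz,\eta'\rangle .
\end{equation}
Hence the bilinear form $\langle az,(a+b)z'\rangle$ is symmetric. It is positive semidefinite, as one sees by adding the two inequalities \eqref{support} between $Jy$ and $Jy_0$ and letting $y\to y_0$. A null vector of a semidefinite form lies in its kernel, and $a+b$ is onto. Therefore $\langle az,(a+b)z\rangle>0$ whenever $az\ne0$.

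We claim that for each $\eta\ne0$ there is a $z$ with $Q(\eta,z)>-\frac12|\eta|^2$. This is clear if $Q(\eta,\cdot)$ is unbounded above. Otherwise it has a maximum point $z$, and \eqref{B} gives $\mathcal B((\eta-az,0),(0,z'))=0$ for all $z'$. The mixed second derivative of $d^2$ is nondegenerate, since $\exp_{x_0}$ is a diffeomorphism. So $\eta=az$, and $Q(\eta,z)=\frac12\langle az,bz\rangle>-\frac12|\eta|^2$. This proves the claim.

By compactness, finitely many $z$ serve for all unit vectors $\eta$. By homogeneity and \eqref{taylor}, there is then a $\delta>0$ such that
\[
u(\exp_{x_0}\eta)\ge u(x_0)+\langle\xi,\eta\rangle-(\tfrac12-2\delta)|\eta|^2
\]
for small $\eta$. Define $\varphi(\exp_{x_0}\eta)=u(x_0)+\langle\xi,\eta\rangle-(\frac12-\delta)|\eta|^2+\frac12\delta r^2$ on $\tB(x_0,r)$. For small $r$ this ball misses $P$, we have $\varphi<0$ and $\Hess\varphi>-g$ on it, and $\varphi<u$ near its boundary. Replacing $u$ by $\max(u,\varphi)$ in the ball produces a competitor in the definition of $u_P$ which exceeds $u$ at $x_0$. This is a contradiction.
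\end{proof}

\begin{lemma}\label{MA}
Let $\vartheta\ge0$ be a continuous function on $X$ with compact support, and let $f:TX\to[0,1]$ be continuous. Let $u_j$ be smooth functions converging uniformly to $u_P$, with $|\nabla u_j|\le1$ and $\Hess u_j\ge-g$ on $(\supp\vartheta)_3$. Then
\[
\limsup_{j\to\infty}\int_X\vartheta\,f(\nabla u_j)\det(g+\Hess u_j)
\le\omega_n\sum_{p\in P}\vartheta(p)+\int_{\{y:\,\tB(y,1)\cap P=\emptyset\}}\vartheta(y)f(0_y)\,dy .
\]
The integrals on the left are bounded by a constant depending only on $X$ and $\vartheta$.
\end{lemma}

\begin{proof}
Let $Y$ be the open $1$-neighbourhood of $\supp\vartheta$. For $y\in Y$, let $J_jy$ minimize $u_j+d(\cdot,y)^2$ on the closed ball of radius $2$ about $y$. It is the unique point $x$ of that ball with $y=\exp_x(\frac12\nabla u_j)$. Thus $J_j$ is a smooth embedding of $Y$, and its image contains $\supp\vartheta$. It preserves orientation, as we see by replacing $u_j$ with $tu_j$, $0\le t\le1$. With $\Phi_j=\nabla u_j\circ J_j$, the integral on the left equals $\int_Y\Phi_j^*(\vartheta f\Theta)$.

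By \eqref{strong} and its analogue for $u_j$, the maps $\Phi_j$ converge uniformly to $\Phi$, and their derivatives are bounded in terms of $X$ and $Y$ only. This gives the last assertion. By the weak continuity of Jacobian minors, the integrals converge to $\int_Y\Phi^*(\vartheta f\Theta)$.

By Lemma \ref{degenerate}, only the sets $\{Jy\in P\}$ and $\{u(Jy)=0\}$ contribute to this limit. Recall that two Lipschitz maps have the same derivative almost everywhere on the set where they agree. On $\{Jy=p\}$ the map $\Phi$ agrees with the diffeomorphism $2\exp_p^{-1}:X\to T_pX$, and $|\Phi|\le1$. Since $\Theta$ restricts to Lebesgue measure on $T_pX$, this set contributes at most $\omega_n\vartheta(p)$. On $\{u(Jy)=0\}$ we have $\Phi(y)=0$ and $Jy=y$, so $\Phi^*\Theta=dv$ almost everywhere there. At such points \eqref{support} gives $-\frac12\ge-\frac12d(y,p)^2$ for all $p\in P$. The lemma follows.
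\end{proof}

\section{A covering inequality for volumes}

\begin{theorem}\label{cover}
Let $M^n$ be complete with nonpositive sectional curvature. Let $E,E'\subset M$ be compact and $s,\alpha>0$. Suppose that
\[
|\tB(\tilde x,s)\cap\pi^{-1}(E')|\ge\alpha\qquad\text{for every }x\in E.
\]
Then
\begin{equation}\label{main}
|E|\le\frac{2\omega_ns^n}{\alpha}\,|E'|+C(n)\,s^2\int_{E_{3s}}|R| .
\end{equation}
\end{theorem}

\begin{proof}
By scaling we may assume that $s=1$. Let $d_E$ denote the distance to $E$, and also its lift to $X$.

\emph{Step 1: a random function.} Let $P$ be the Poisson point process on $\pi^{-1}(E')$ with intensity $\alpha^{-1}dv$. It is almost surely locally finite, and its law is $\Gamma$-invariant. For a bounded Borel set $W\subset X$, the expected number of points of $P$ in $W$ is $\lambda=\alpha^{-1}|W\cap\pi^{-1}(E')|$, and the probability that there is none is $e^{-\lambda}$.

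The envelope satisfies $u_{\gamma P}(\gamma x)=u_P(x)$ for $\gamma\in\Gamma$. We call random functions and fields with this property equivariant. The envelope is also measurable in $P$. Indeed, for finite sets it depends continuously on the points, since it is $1$-Lipschitz. In general it is the decreasing limit of the envelopes of $P\cap\tB(x_0,j)$.

We smooth $u_P$ by the Greene--Wu convolution \cite{GW1},
\[
u^\varepsilon(x)=\int_{T_xX}u_P(\exp_x\varepsilon\eta)\,\phi(|\eta|)\,d\eta,
\]
where $\phi(|\eta|)$ is a smooth probability density supported in the unit ball. Over the compact set $E_8$, a parallel field $\eta(t)$ of length at most $1$ along a unit speed geodesic gives a curve $\exp(\varepsilon\eta(t))$ of speed $1+O(\varepsilon)$ and acceleration $O(\varepsilon)$. Since $u_P$ is semiconvex and $1$-Lipschitz, it follows that $|\nabla u^\varepsilon|\le1+O(\varepsilon)$ and $\Hess u^\varepsilon\ge-(1+O(\varepsilon))g$ there. So there is a $C_0$, depending on $M$ and $E$ but not on $P$, such that for small $\varepsilon$ the function $u_\varepsilon=(1-C_0\varepsilon)u^\varepsilon$ satisfies
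\[
|\nabla u_\varepsilon|\le1,\qquad\Hess u_\varepsilon\ge-(1-\varepsilon)g\qquad\text{on }\pi^{-1}(E_8).
\]
These functions are equivariant and tend to $u_P$ uniformly. For fixed $\varepsilon$, each derivative of $u_\varepsilon$ is bounded on $\pi^{-1}(E_8)$ independently of $P$, because $|u_P|\le\frac12$.

\emph{Step 2: the flow.} Fix $\varepsilon$. For $y\in\pi^{-1}(E_6)$ and $0\le t\le1$, the function $tu_\varepsilon+\frac12d(\cdot,y)^2$ has Hessian at least $\varepsilon g$ on $\tB(y,2)$, and its gradient points outward on the boundary. So it has a unique critical point $x$ in this ball. This point depends smoothly on $(y,t)$, and $y=\exp_x(t\nabla u_\varepsilon)$. Let $v(y,t)$ be the velocity at time $t$ of the geodesic $t'\mapsto\exp_x(t'\nabla u_\varepsilon)$.

Then $v$ is equivariant, $|v|\le1$, and \eqref{flow} holds. We have $v(\cdot,0)=\nabla u_\varepsilon$, and for $t>0$ the field $v(\cdot,t)$ is the gradient of $y\mapsto u_\varepsilon(x)+d(x,y)^2/2t$. By the implicit function theorem, each derivative of $v$ is bounded on $\pi^{-1}(E_5)\times[0,1]$ independently of $P$.

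We have $A\ge0$ on $\pi^{-1}(E_4)\times[0,1]$. To see this, let $Z$ solve $\nabla_tZ=\frac12HZ$ along a trajectory. Since $H$ commutes with $A$, \eqref{ricc} gives $\frac d{dt}\langle AZ,Z\rangle=\tau\cK(Z,Z)\ge0$. As $A>0$ at $t=0$, the assertion follows. Thus all of Lemma \ref{laws} applies over $E_4$.

The expectation $\mathbb Ef$ of an equivariant random function $f$ is $\Gamma$-invariant, so we may put
\[
\I(f)=\int_M\mathbb Ef\,dv .
\]
Let $Y$ be an equivariant random vector field, supported over $E_3$, which is bounded and Lipschitz uniformly in $P$. Then $\mathbb EY$ descends to a compactly supported Lipschitz field on $M$, and therefore
\begin{equation}\label{ibp}
\I(\dv Y)=\int_M\dv(\mathbb EY)\,dv=0 .
\end{equation}

\emph{Step 3: the curvature estimate.} Let $\chi=\min\{1,(3-d_E)_+\}$, and let $\chi^0$ stand for the indicator function of $\{d_E\le3\}$. Set
\[
y_k=\int_0^1\tau\,\I\big(\chi^k(q_k+m_k)\big)\,dt .
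\]
We claim that $y_{k+1}\le Cy_k$ for $0\le k\le n-2$.

Put $\psi=n+1-\frac12|v|^2$ and $\varphi=\tau^2\psi\chi^{k+1}$. Multiply \eqref{q} by $\tau\psi\chi^{k+1}$, and integrate by parts in $t$ and by \eqref{ibp}. The boundary term at $t=1$ vanishes, and the one at $t=0$ is nonpositive. Since $n\le\psi\le n+1$, we get
\begin{equation}\label{step}
n\int_0^1\tau\,\I(\chi^{k+1}q_{k+1})\,dt
\le Cy_k+\int_0^1\I\big(-q_k(\partial_t+\nabla_v)\varphi+\langle F_k,\nabla\varphi\rangle\big)\,dt .
\end{equation}
By \eqref{flow} we have $(\partial_t+\nabla_v)\psi=0$, so $|(\partial_t+\nabla_v)\varphi|\le C\tau\chi^k$. Moreover $\tau\nabla\psi=-\tau Hv=v-Av$. Hence \eqref{F} gives
\begin{align*}
\langle F_k,\nabla\varphi\rangle
&\le C\tau\chi^k|F_k|-\tau\chi^{k+1}\langle F_k,Av\rangle\\
&\le C\tau\chi^k(q_k+m_k)-\tau\chi^{k+1}\big(\tfrac12m_{k+1}-(n-1)q_{k+1}\big).
\end{align*}
Substituting in \eqref{step}, we obtain $\int_0^1\tau\,\I\big(\chi^{k+1}(q_{k+1}+\frac12m_{k+1})\big)dt\le Cy_k$. This proves the claim. Since $q_0+m_0\le|R|$, we conclude that
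\begin{equation}\label{chain}
\int_0^1\tau\,\I(\chi^{n-1}m_{n-1})\,dt\le C\int_{E_3}|R| .
\end{equation}
Here $C$ depends only on $n$, and in particular not on $\varepsilon$.

\emph{Step 4: conclusion.} Let $0<\delta\le1$, and let $\beta$ be a smooth nonincreasing function equal to $1$ on $(-\infty,0]$ and to $0$ on $[\delta,\infty)$. The function $\zeta=\beta(d_E-\tau|v|)$, extended by zero, is supported over $E_2$, where $\chi=1$. Almost everywhere we have
\[
(\partial_t+\nabla_v)(d_E-\tau|v|)=\langle\nabla d_E,v\rangle+|v|\ge0,
\]
so $(\partial_t+\nabla_v)\zeta\le0$. Multiply \eqref{det} by $\zeta$ and integrate by parts. At $t=1$ we have $A=g$, and $\zeta=1$ over $E$. Using \eqref{chain}, we find
\begin{equation}\label{almost}
|E|\le\I\big((\zeta\det A)|_{t=0}\big)+C\int_{E_3}|R| .
\end{equation}
Choose a continuous $\vartheta\ge0$ with compact support in $\pi^{-1}(E_3)$ such that $\sum_{\gamma\in\Gamma}\vartheta\circ\gamma$ is at most $1$ everywhere and equals $1$ over $E_2$. The first term on the right of \eqref{almost} is then
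\[
\mathbb E\int_X\vartheta\,\beta(d_E-|\nabla u_\varepsilon|)\det(g+\Hess u_\varepsilon).
\]
Let $\varepsilon\to0$ along a sequence. Lemma \ref{MA}, with its uniform bound, and Fatou's lemma give
\[
|E|\le\frac{\omega_n}\alpha|E'|+\int_M\beta(d_E(x))\exp\Big(-\frac{|\tB(\tilde x,1)\cap\pi^{-1}(E')|}\alpha\Big)dx+C\int_{E_3}|R| .
\]
As $\delta\to0$, the middle term tends to a limit which is at most $e^{-1}|E|$. Since $1-e^{-1}>\frac12$, this proves \eqref{main}.
\end{proof}

\begin{corollary}\label{ball}
For $x\in M$ and $s>0$,
\[
\tV(x,s)\le2\omega_ns^n+Cs^2\int_{\tB(\tilde x,4s)}|R| .
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{cover} to the manifold $X$. Take for $E$ and $E'$ the closed balls about $\tilde x$ of radii $s-\delta$ and $\delta$, with $\alpha=|E'|$, and let $\delta\to0$.
\end{proof}

\section{Volume doubling and gap theorems}

In this section we fix $o\in M$, write $B_r=B_r(o)\subset M$ and $V(r)=|B_r|$, and define $k(r)$ by \eqref{k}. Distance spheres have measure zero, so closed and open balls have the same volume. Put $\Lambda=4^{n+1}$.

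\begin{theorem}\label{doubling}
There is an $\varepsilon_1=\varepsilon_1(n)>0$ with the following property. Let $M^n$ be complete with nonpositive sectional curvature, and let $0<\delta\le r/2$. If
\begin{equation}\label{small}
\frac{\delta^2}{V(t)}\int_{B_t}|R|\le\varepsilon_1\qquad\text{for all }t\in[r,r+12\delta],
\end{equation}
then $V(r)\le\Lambda V(r-\delta)$.
\end{theorem}

\begin{proof}
For $x\in\overline B_r$, let $z$ be the point at distance $\min\{d(o,x),3\delta/2\}$ from $x$ on a minimal geodesic to $o$. For suitable lifts, $\tB(\tilde z,\delta/2)\subset\tB(\tilde x,2\delta)\cap\pi^{-1}(\overline B_{r-\delta})$. So Theorem \ref{cover} applies with $E=\overline B_r$, $E'=\overline B_{r-\delta}$, $s=2\delta$ and $\alpha=\omega_n(\delta/2)^n$. It gives
\[
V(r)\le\tfrac12\Lambda V(r-\delta)+C\varepsilon_1V(r+6\delta).
\]
Choose $\varepsilon_1$ so that $2C\varepsilon_1\le\Lambda^{-12}$, and suppose that $V(r)>\Lambda V(r-\delta)$. Then $V(r+6\delta)>\Lambda^{12}V(r)$. Divide $[r,r+6\delta]$ into twelve intervals of length $\delta_1=\delta/2$. One of them, say $[r_1-\delta_1,r_1]$, satisfies
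\[
V(r_1)>\Lambda V(r_1-\delta_1)\ge\Lambda V(r).
\]
Since $[r_1,r_1+12\delta_1]\subset[r,r+12\delta]$, the pair $(r_1,\delta_1)$ again satisfies \eqref{small} and violates the conclusion. Repeating the argument, we get radii $r_j\le r+12\delta$ with $V(r_j)>\Lambda^jV(r)$ for all $j$. This is impossible.
\end{proof}

\begin{corollary}
If $k(r)\le k_0$ for all large $r$, where $k_0\ge1$, then $V(r)=O\big(r^{C\sqrt{k_0}}\big)$.
\end{corollary}

\begin{proof}
For large $r$, Theorem \ref{doubling} applies with $\delta=r\min\{\frac12,\sqrt{\varepsilon_1/k_0}\}$. Now iterate.
\end{proof}

The next theorem carries information from $M$ up to its universal cover.

\begin{theorem}\label{lift}
There is an $\varepsilon_2=\varepsilon_2(n)>0$ with the following property. Let $M^n$ be complete with nonpositive sectional curvature, and suppose that $k\le\varepsilon_2$ on $[r,112r]$. Then $\tV(o,3r)\le Cr^n$, and
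\begin{equation}\label{density}
t^{2-n}\int_{\tB(\tilde o,t)}|R|\le C\,k(r)\qquad\text{for all }0<t\le r.
\end{equation}
\end{theorem}

\begin{proof}
Take $\varepsilon_2\le\varepsilon_1$. Apply Theorem \ref{doubling} at the radii $2r,4r,8r,16r$, with $\delta$ equal to half the radius. This gives $V(16r)\le\Lambda^4V(r)$.

For $x\in\overline B_r$, the ball $\tB(\tilde x,4r)$ lies over $B_{5r}$ and contains the ball of radius $3r$ about a lift of $o$. By Theorem \ref{cover} with $E=\overline B_r$, $E'=\overline B_{5r}$, $s=4r$ and $\alpha=\tV(o,3r)$,
\[
V(r)\le\frac{2\omega_n(4r)^n}{\tV(o,3r)}V(5r)+C\varepsilon_2V(13r)
\le\Lambda^4\Big(\frac{2\omega_n(4r)^n}{\tV(o,3r)}+C\varepsilon_2\Big)V(r).
\]
For small $\varepsilon_2$ this proves the first assertion.

We finish by counting sheets, as in \cite{CL2}. Let $N$ be the number of $\gamma\in\Gamma$ with $d(\tilde o,\gamma\tilde o)<2r$. Each point of $B_r$ has at most $N$ lifts in $\tB(\tilde o,r)$ and at least $N$ lifts in $\tB(\tilde o,3r)$. Hence
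\[
\int_{\tB(\tilde o,r)}|R|\le N\int_{B_r}|R|\le\frac{\tV(o,3r)}{V(r)}\int_{B_r}|R|\le Cr^{n-2}k(r).
\]
Together with Lemma \ref{mono}, this gives \eqref{density}.
\end{proof}

\begin{theorem}\label{gap}
Let $M$ be a complete connected Riemannian manifold of nonpositive sectional curvature. If for some $o\in M$
\[
\frac1{\vol B_r(o)}\int_{B_r(o)}|R|\,dv=o(r^{-2})\qquad\text{as }r\to\infty,
\]
then $M$ is flat.
\end{theorem}

\begin{proof}
Theorem \ref{lift} applies for all large $r$. Fix $t$ and let $r\to\infty$ in \eqref{density}. We get $R\equiv0$, so all sectional curvatures vanish.
\end{proof}

\begin{example}
Let $\Sigma$ be a plane with a complete metric whose curvature is nonpositive and compactly supported, with total curvature $-\theta<0$. On $M=\Sigma\times\mathbb R^{n-2}$ we have $V(r)\sim(1+\frac\theta{2\pi})\omega_nr^n$ and $\int_{B_r}|R|\sim2\theta\omega_{n-2}r^{n-2}$. Thus $k(r)\to2n\theta/(2\pi+\theta)$, which is arbitrarily small. So the decay rate in Theorem \ref{gap} is optimal in every dimension.
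\end{example}

\begin{corollary}\label{kahler}
Let $M$ be a complete K\"ahler manifold of complex dimension $m$ with nonpositive sectional curvature. If $\int_{B_r}|R|^p=o\big(r^{-2p}V(r)\big)$ for some $p\ge1$, then the universal cover of $M$ is holomorphically isometric to $\mathbb C^m$.
\end{corollary}

\begin{proof}
By H\"older's inequality $k(r)\to0$, so $M$ is flat.
\end{proof}

\begin{remark}
If $M$ has a pole, then $V(r)\ge\omega_{2m}r^{2m}$. Hence the case $p=2$ contains \cite[Corollary 3.10(i)]{DL}, where the growth exponent is at most $2m-4$. The constancy of the scalar curvature and the pointwise lower curvature bound assumed there are not needed.
\end{remark}

\section{Application to the topology of closed manifolds}

In this section $M$ is closed. We first define a length scale on which $X$ has controlled volume growth, and estimate it by the scalar curvature. We then carry out the thick--thin decomposition at this scale.

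\subsection{The regularity radius}

\begin{definition}
The \emph{regularity radius} at $x\in M$ is
\[
\rho(x)=\sup\{r>0:\ \tV(y,r)\le4\omega_nr^n\text{ for all }y\in M\text{ with }d(x,y)\le r\}.
\]
\end{definition}

The monotonicity of $\tV(y,r)/r^n$ shows that $\rho>0$ and $\rho(x')\ge\rho(x)-d(x,x')$. So either $\rho\equiv\infty$, or $\rho$ is finite and $1$-Lipschitz. Also $\tV(x,r)\le4\omega_nr^n$ for $r\le\rho(x)$. We use the same letter for the lift of $\rho$ to $X$.

\begin{theorem}\label{Lp}
Let $M^n$ be closed with nonpositive sectional curvature. For every $p>1$,
\[
\int_M\rho^{-2p}\le C(n,p)\int_M|R|^p .
\]
\end{theorem}

\begin{proof}
We prove a good-$\lambda$ inequality for the sets $\Omega(s)=\{\rho<s\}$. Given $L\ge1$, split $\Omega(s)$ into
\[
\Omega'=\{x\in\Omega(s):\ \tV(x,10s)\ge L\omega_n(10s)^n\},\qquad\Omega''=\Omega(s)\setminus\Omega'.
\]
For a compact set $E\subset\Omega'$, apply Theorem \ref{cover} at scale $10s$, with $E'=E_{10s}$ and $\alpha=L\omega_n(10s)^n$. Since $E_{30s}\subset\Omega(31s)$, we obtain
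\begin{equation}\label{big}
|\Omega'|\le\frac2L|\Omega(31s)|+Cs^2\int_{\Omega(31s)}|R| .
\end{equation}

Each $x\in\Omega(s)$ is within distance $s$ of a point $y$ with $\tV(y,s)>4\omega_ns^n$. Corollary \ref{ball} then gives $\int_{\tB(\tilde x,5s)}|R|\ge cs^{n-2}$. By Fubini's theorem on $(X\times X)/\Gamma$,
\[
cs^{n-2}|\Omega''|\le\int_M|R|(z)\,\big|\tB(\tilde z,5s)\cap\pi^{-1}(\Omega'')\big|\,dz .
\]
If the set in the integrand contains a point $\tilde x$, then it lies in $\tB(\tilde x,10s)$, and $z\in\Omega(6s)$. Therefore $|\Omega''|\le CLs^2\int_{\Omega(6s)}|R|$. Adding this to \eqref{big}, we get
\[
|\Omega(s)|\le\frac2L|\Omega(31s)|+C_1Ls^2\int_{\Omega(31s)}|R|
\le\frac3L|\Omega(31s)|+C_1Ls^2\int_{\{C_1L^2s^2|R|>1\}}|R|,
\]
where $C_1=C_1(n)$. Multiply by $2ps^{-2p-1}$ and integrate over $s>0$. Since $p>1$, the result is
\[
\int_M\rho^{-2p}\le\frac{3\cdot31^{2p}}L\int_M\rho^{-2p}+C(n,p,L)\int_M|R|^p .
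\]
The left side is finite, as $M$ is closed. Taking $L=6\cdot31^{2p}$ completes the proof.
\end{proof}

\subsection{The case of negative curvature}

We use the following result of Breuillard, Green and Tao \cite[Corollary 11.2]{BGT}. For each $K\ge1$ there is an integer $K'\ge1$ with this property. Let a group $G$ be generated by a finite symmetric set $S$ containing the identity. If some finite set $W\subset G$ satisfies $|W^2|\le K|W|$ and $S^{K'}\subset W$, then $G$ is virtually nilpotent. As in \cite{BGT}, this implies a Margulis lemma.

\begin{lemma}\label{margulis}
There is a $\mu=\mu(n)\in(0,\frac14]$ such that, for $x\in X$ and finite $r\le\rho(x)$, the elements $\gamma\in\Gamma$ with $d(x,\gamma x)\le\mu r$ generate a virtually nilpotent group.
\end{lemma}

\begin{proof}
Put $K=4\cdot8^n$ and $\mu=1/(4K')$. Let $S$ be the set of these elements, $G=\langle S\rangle$, and $W=\{\gamma\in G:d(x,\gamma x)\le r/4\}$. Then $S^{K'}\subset W$. Choose a maximal subset of $W^2x$ whose points are more than $r/4$ apart. The balls of radius $r/8$ about these points are disjoint and lie in $\tB(x,r)$, so there are at most $K$ of them. By maximality, $W^2$ is covered by $K$ left translates of $W$. Hence the quoted result applies.
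\end{proof}

The rank of a group is the least number of its generators.

\begin{theorem}\label{betti}
Let $M^n$, $n\ge3$, be a closed connected manifold of negative sectional curvature. More generally, let the curvature be nonpositive and $\pi_1(M)$ word hyperbolic. Then for every field $\mathbb F$,
\[
\rank\pi_1(M)+\sum_{j=0}^nb_j(M;\mathbb F)\le C(n)\int_M|R|^{n/2}dv .
\]
If $n\ge4$, then also
\[
\sum_{j=0}^n\log|\tors H_j(M;\mathbb Z)|\le C(n)\int_M|R|^{n/2}dv .
\]
\end{theorem}

\begin{proof}
The group $\Gamma$ is torsion free and hyperbolic. So its virtually nilpotent subgroups are cyclic, and each nontrivial element lies in a unique maximal cyclic subgroup, which is its own normalizer (cf. \cite[III.$\Gamma$.3]{BH}). As $M$ is closed and aspherical, $\Gamma$ is not cyclic. Hence $\rho$ is finite by Lemma \ref{margulis}.

Let $\ell(x)=\min_{\gamma\ne1}d(\tilde x,\gamma\tilde x)$, which is twice the injectivity radius at $x$. Define the thin part $T=\{x\in M:\ell(x)<\mu\rho(x)/2\}$.

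\emph{Step 1: covering the thick part.} Put $r(x)=\mu\rho(x)/100$, a $\frac1{400}$-Lipschitz function. Choose a maximal family $x_1,\dots,x_N\in M\setminus T$ such that the balls $B(x_i,r_i/3)$ are disjoint, where $r_i=r(x_i)$. Then the balls $U_i=B(x_i,r_i)$ cover $M\setminus T$. Since $\ell(x_i)\ge50r_i$, we have $|B(x_i,r_i/3)|\ge\omega_n(r_i/3)^n$. On this ball $\rho\le2\rho(x_i)$. By Theorem \ref{Lp} with $p=n/2$,
\begin{equation}\label{N}
N\le C\int_M\rho^{-n}\le C\int_M|R|^{n/2}.
\end{equation}

If $U_j$ meets $U_i$, then $\frac12\le r_j/r_i\le2$ and $B(x_j,r_j/3)\subset B(x_i,4r_i)$. The last ball has volume at most $4\omega_n(4r_i)^n$. So each $U_i$ meets at most $C$ of the others. Moreover a lift of $U_i$ meets at most one lift of $U_j$. Hence every nonempty intersection of these balls is isometric to a convex subset of $X$. By the nerve theorem, $U=\bigcup U_i$ is homotopy equivalent to a simplicial complex with $N$ vertices, each of degree at most $C$.

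\emph{Step 2: the thin part.} For $x\in\pi^{-1}(T)$, the elements with $d(x,\gamma x)\le\mu\rho(x)$ generate a nontrivial cyclic group, by Lemma \ref{margulis}. Let $Z(x)$ be the maximal cyclic subgroup containing it. An element $\gamma\ne1$ with $d(x,\gamma x)<\mu\rho(x)/2$ satisfies $d(x',\gamma x')\le\mu\rho(x')$ whenever $d(x,x')\le3r(x)$. So $Z(x)$ is locally constant, and it is constant on the intersection of $\pi^{-1}(T)$ with any lift of a ball $U_i$.

Thus $\pi^{-1}(T)$ is the disjoint union of the nonempty open sets $T_Z=\{x:Z(x)=Z\}$. We have $\gamma T_Z=T_{\gamma Z\gamma^{-1}}$, so the stabilizer of $T_Z$ is $Z$. It follows that the inclusion into $M$ of each component of $T$ factors through some $X/Z$, which is homotopy equivalent to a circle. Consequently, for any local coefficients on $M$,
\begin{equation}\label{zero}
H_j(T)\longrightarrow H_j(M)\quad\text{is zero for }j\ge2 .
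\end{equation}

\emph{Step 3: the rank.} The sets $T_Z$ and the lifts of the $U_i$ form an open cover of $X$. Since $X$ is connected and $\Gamma$ is not cyclic, $N\ge1$. The intersection graph of this cover is connected. The group $\Gamma$ acts on it without inversions, with trivial or cyclic vertex stabilizers. A lifted ball meets at most $C$ other lifted balls and at most one $T_Z$. So the quotient graph has at most $CN$ edges and vertices. Now $\Gamma$ is generated by the stabilizers of the vertices in a lift of a maximal tree of the quotient, together with one element for each remaining edge. Hence $\rank\Gamma\le CN$.

\emph{Step 4: homology.} Let $\mathcal O$ be the orientation system of $M$, and let $\mathcal G$ be one of $\mathbb F$, $\mathbb Z$, $\mathcal O$. Write $M=M_1\cup M_2$, where $M_1\subset U$ and $M_2\subset T$ are compact smooth domains meeting along their common boundary. (If $U=M$, take $M_2=\emptyset$.) By excision and Poincar\'e--Lefschetz duality, the map $H^j(M,M_1;\mathcal G)\to H^j(M;\mathcal G)$ corresponds to
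\[
H_{n-j}(M_2;\mathcal G\otimes\mathcal O)\longrightarrow H_{n-j}(M;\mathcal G\otimes\mathcal O).
\]
By \eqref{zero} this vanishes for $j\le n-2$. Restriction to $M_1$ is therefore injective in these degrees, and so
\begin{equation}\label{inj}
H^j(M;\mathcal G)\longrightarrow H^j(U;\mathcal G)\quad\text{is injective for }j\le n-2 .
\end{equation}
By Step 1, $b_j(M;\mathbb F)\le CN$ for $j\le n-2$. Also $b_{n-1}(M;\mathbb F)=\dim H_1(M;\mathbb F\otimes\mathcal O)\le\rank\Gamma$, and $b_n(M;\mathbb F)\le1\le N$. With \eqref{N}, this proves the first inequality.

For the torsion we use Gabber's estimate (cf. \cite{BGSa}). With $\mathcal G=\mathbb Z$ or $\mathcal O$, the coboundary maps of the nerve are integer matrices with at most $CN$ columns, each of length at most $C$. The order of the torsion of the cokernel of an integer matrix divides each nonzero minor of maximal size. By Hadamard's inequality, $\log|\tors H^j(U;\mathcal G)|\le CN$.

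Now let $n\ge4$. For $j\le n-3$ we have $\tors H_j(M;\mathbb Z)\cong\tors H^{j+1}(M;\mathbb Z)$, and by duality $H_{n-2}(M;\mathbb Z)\cong H^2(M;\mathcal O)$. All these groups are covered by \eqref{inj}. Finally, $\tors H_{n-1}(M;\mathbb Z)$ has order at most $2$, and $H_n(M;\mathbb Z)$ is free. This proves the second inequality.
\end{proof}

Since $b_0=1$, we obtain a scale invariant form of the lower volume bound of Margulis and Heintze (cf. \cite{BGS}).

\begin{corollary}
Every closed negatively curved $n$-manifold satisfies $\int_M|R|^{n/2}dv\ge c(n)>0$.
\end{corollary}

\begin{remark}
(1) The exponent $n/2$ in Theorem \ref{betti} is forced by scaling. (2) Nonpositive curvature alone is not enough. The product of a hyperbolic surface with a small flat torus has arbitrarily small $\int|R|^{n/2}$. (3) The torsion bound fails for $n=3$, even for hyperbolic manifolds \cite{BGSa}. (4) The constant in Theorem \ref{betti} depends on the constant $K'$ of \cite{BGT}, and we do not have an explicit value for it. The results of $\S$3 and $\S$4, and Theorem \ref{Lp}, do not use \cite{BGT}.
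\end{remark}

\end{document}
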